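# Systems of cubic forms in fewer than quadratically many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r$ cubic forms with rational coefficients have a common non-trivial rational zero once the number of variables exceeds a constant multiple of $r^{9/5}(\log 2r)^2$. The best earlier bound is $30r^2$, due to Dietmann and Wooley. Over totally imaginary number fields, and over $\mathbb Q_p$ for every $p$, we show that $O(r^{1+\varepsilon})$ variables suffice; here the exponent $1$ is optimal. The main tool is a version of the circle method which tolerates forms of very small $h$-invariant, provided that there are few of them.

## 1. Introduction

Let $C_1,\dots,C_r$ be cubic forms in $n$ variables over a field $F$. Write $\gamma_F(r)$ for the least integer such that every system of this kind with $n>\gamma_F(r)$ has a non-trivial zero over $F$. Birch [2] showed that $\gamma_{\mathbb Q}(r)$ is finite.

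For a single form, the method goes back to Davenport [5]: either the form satisfies a geometric condition under which the circle method works, or it has a zero for geometric reasons. Davenport needed $16$ variables and Heath-Brown [11] needed $14$. Bernert [1] proved that under the geometric condition the singular series converges absolutely for $n\ge10$. Using his work for the main term, Bonolis, Browning, Glas and Wang [3] have now settled the problem.

**Theorem A.** *We have $\gamma_{\mathbb Q}(1)=9$.*

For systems, not even the order of magnitude is known. Disjoint copies of an anisotropic form in nine variables give $\gamma_F(r)\ge9r$ for all number fields and $p$-adic fields. Schmidt [17] proved $\gamma_{\mathbb Q}(r)\ll r^5$, and Dietmann [6] lowered the exponent to $4$. Lampert, Snowden and Ziegler [13] obtained polynomial bounds in every odd degree. Dietmann [7] gave a quadratic bound over $\mathbb Q_p$ for $p\ge5$. The current record is due to Dietmann and Wooley [8].

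**Theorem B.** *We have $\gamma_F(r)\le30r^2$ for $F=\mathbb Q$ and for every $F=\mathbb Q_p$.*

The exponent $2$ is a natural barrier. A system which cannot be simplified by passing to a subspace may still contain forms of $h$-invariant about $n/r$, while the usual estimates ask for $h\gg r$. Moreover, all the forms may lie in the ideal generated by a few positive definite quadratic forms. The direct circle method then fails, and the quadratic forms cannot be set equal to zero.

On the other hand, Rydin Myerson [16] showed that $25r$ variables suffice for smooth complete intersections. This suggests the following.

**Conjecture 1.** *We have $\gamma_{\mathbb Q}(r)\ll r$.*

## 2. Main results

We do not reach Conjecture 1, but we pass the quadratic barrier.

**Theorem 1.** *We have $\gamma_{\mathbb Q}(r)\ll r^{9/5}(\log2r)^2$.*

By restriction of scalars the same holds over every number field. We have not computed the constant, and claim no improvement on Theorem B for small $r$. In the absence of real places we obtain the optimal exponent.

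**Theorem 2.** *Let $\varepsilon>0$. If $F$ is a totally imaginary number field of degree $D$, then $\gamma_F(r)\ll_{\varepsilon,D}r^{1+\varepsilon}$. Moreover $\gamma_{\mathbb Q_p}(r)\ll_\varepsilon r^{1+\varepsilon}$, uniformly in $p$.*

Both theorems rest on a replacement for Davenport's geometric condition. A *system* on a vector space $V$ consists of symmetric bilinear forms $B_\mu$ and symmetric trilinear forms $\Gamma_\alpha$, depending linearly on $\mu\in W=F^k$ and $\alpha\in E=F^r$. Quadratic polynomials $Q_\mu$ and cubic polynomials $C_\alpha$ give a system through their *polar forms*, that is, their second and third differences. In characteristic zero we identify forms with their polar forms.

For a linear map $\lambda:V\to W$ put
$$(\lambda\cdot B)(x,y,z)=B_{\lambda x}(y,z)+B_{\lambda y}(x,z)+B_{\lambda z}(x,y).$$
Let $h(B)$ be the least codimension of a subspace on which $B$ vanishes. Let $h_W(\Gamma)$ be the least codimension of a subspace on which $\Gamma=\lambda\cdot B$ for some $\lambda$. This is a relative $h$-invariant, in the spirit of the relative rank of Lampert and Ziegler [14].

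In characteristic zero we compute these invariants over $\overline F$, and the *size* of a set is its dimension. Over $\mathbb F_p$ we compute them over $\mathbb F_p$, and the size of a set $\Sigma$ is $\log_p|\Sigma|$. We call $W$, respectively $E$, *$K$-regular* if for every $\rho\ge0$ the set
$$\{\mu:h(B_\mu)\le\rho\},\qquad\text{respectively}\qquad\{\alpha:h_W(\Gamma_\alpha)\le\rho\},$$
has size at most $\rho/K$. The system is $K$-regular if both are. The least value $h_{\min}$ of these invariants at a non-zero $\mu$ or $\alpha$ is then at least $K$, but it may be far smaller than $r$.

**Theorem 3.** *Let $0<\varepsilon\le1$ and $N\ge N_0(\varepsilon)$. Consider an $N^\varepsilon$-regular system of $k$ quadratic and $r$ cubic forms over $\mathbb Q$ in $n\ge1$ variables, where $k+r\le N$. If it has a non-singular real zero, then*
$$\sum_{\substack{x\in\mathbb Z^n\\Q(x)=0,\ C(x)=0}}e^{-\pi|x|^2/P^2}\sim\mathfrak S\,\mathfrak I\,P^{n-2k-3r}$$
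*as $P\to\infty$, with $\mathfrak S,\mathfrak I>0$. In particular, it has a non-trivial rational zero.*

No $p$-adic hypothesis is needed. Sections 3 to 5 show how regularity can be achieved, and Sections 6 to 8 prove Theorem 3. The last two sections deduce Theorems 2 and 1. Over $\mathbb Q$, the auxiliary quadratic forms are given prescribed ratios instead of being set to zero, and a parity argument shows that some rational choice of ratios is attained over $\mathbb R$.

Several ideas are borrowed. Reducing a system to forms of lower degree is Schmidt's strategy [17], and the use of tangent spaces is Davenport's [5]. Minimal models appear in [7, 8]. Comparing exponential sums at two frequencies is Rydin Myerson's repulsion principle [16]. Other debts are noted where they occur.

### 2.1. Notation

We write $c,C,K_0$ for positive constants which may change from line to line. Outside Section 8, these and all implied constants are independent of the system and of $p$, unless stated otherwise. We use $e(\cdot)$ for the standard character of $\mathbb R/\mathbb Z$ or $\mathbb Q_p/\mathbb Z_p$, and $\mathbb E$ for an average.

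The *overlap* of subspaces $V_i\subset V$ with annihilators $R_i\subset V^*$ is $\sum\dim R_i-\dim\sum R_i$. It is the codimension of the image of $V$ in $\bigoplus V/V_i$.

## 3. Review of the $h$-invariant

Both invariants are subadditive, and $h(B)\le\operatorname{rk}B\le2h(B)$. Passing to a subspace of $W$ of codimension $t$ raises $h_W$ by at most $t$.

We say that $W$ has *defect $t$* on $V'\subset V$ if every $d$-dimensional subspace of $W$ that vanishes on a subspace of codimension $u$ in $V'$ satisfies $d\le t+u/3$. This property passes to larger subspaces of $V$. If $W$ is $K$-regular with $K\ge3$, it has defect $u/K$ on every subspace of codimension $u$.

If $\lambda\cdot B=0$ on $V'$, then the forms in $\lambda(V')$ vanish on $\ker\lambda$. So defect $t$ implies $\operatorname{rk}\lambda\le2t$.

**Lemma 1.** *Let $W$ be $K$-regular with $K\ge6$, and let $R\ge0$. There is a subspace $W_1\subset W$ of codimension at most $R/K$, defined over the ground field, whose non-zero members have $h>R$. It has defect $0$ on every subspace of codimension at most $R/2$.*

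*Proof.* Let $\Sigma=\{\mu:h(B_\mu)\le R\}$. In characteristic zero take $W_1$ general. Over $\mathbb F_p$ take $W_1$ maximal with $W_1\cap\Sigma=\{0\}$, so that $W=W_1+\Sigma$. If $d\ge1$ independent members of $W_1$ vanish after a further restriction of codimension $u$, then $u>R/2$, and hence $d\le2u/K$. ∎

**Lemma 2.** *Let $V_1,\dots,V_4\subset V$ have overlap $\omega$, and let $W$ have defect $t$ on $V_0=\bigcap V_i$. There is a subspace $V^\flat$ of codimension at most $4\omega$, depending only on the $V_i$, such that for all $B$ and $\Gamma$*
$$h(B|_{V^\flat})\ll\max_ih(B|_{V_i}),\qquad h_W(\Gamma|_{V^\flat})\ll t+\max_ih_W(\Gamma|_{V_i}).$$

*Proof.* Consider all relations $l_1+\dots+l_4=0$ with $l_i\in R_i$, and let $V^\flat$ be the common kernel of the $l_i$ which occur. Restricting to $V^\flat$ makes the overlap zero and does not change $V_0$.

Let $\rho=\max h_W(\Gamma|_{V_i})$. Shrink each $V_i$ so that $\Gamma=\lambda_i\cdot B$ on it, and remove the new overlap in the same way. This costs codimension $O(\rho)$ and raises the defect by $O(\rho)$. Now $V=V_0\oplus Y_1\oplus\dots\oplus Y_4$, where $V_i$ is the sum omitting $Y_i$. On $V_i\cap V_j$ the map $\lambda_i-\lambda_j$ has rank $O(t+\rho)$.

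Define $\lambda$ to be $\lambda_1$ on $V_1$ and $\lambda_2$ on $Y_1$. After shrinking each of the five summands by codimension $O(t+\rho)$, we have $\lambda=\lambda_i$ on $V_i$ for every $i$. Any three summands lie in some $V_i$, so $\Gamma=\lambda\cdot B$. The proof for $B$ is the same, without $\lambda$. ∎

We also need a well-known fact of Flanders type.

**Lemma 3.** *Over any field, a linear space of symmetric bilinear forms of rank at most $R$ vanishes on a subspace of codimension at most $2R$.*

*Proof.* Let $A$ be a member of maximal rank, which we may call $R$. Suppose that a member $M$ has rank $s$ on $\ker A$. Take Schur complements with respect to an invertible $s\times s$ block of $M|_{\ker A}$. This gives
$$2R\ge\operatorname{rk}M+\operatorname{rk}(A+M)\ge2s+R.$$
Hence $s\le R/2$, and we iterate on $\ker A$. ∎

Finally we introduce the conditions that minimisation will provide. All subspaces in these definitions are defined over the ground field.

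- $W$ is *$m$-stable* if $u\ge md$ whenever a $d$-dimensional subspace of $W$ vanishes on a subspace of codimension $u$.
- A subspace $A\subset E$ is *reducible at cost $(u,v)$* if there are a subspace $V'$ of codimension at most $u$ and a space $W'$ of symmetric bilinear forms of dimension at most $v$, with $h_{W+W'}(\Gamma_\alpha|_{V'})=0$ for all $\alpha\in A$.
- $E$ is *$m$-stable* if this always implies $u+v\ge m\dim A$.

## 4. Regularity in characteristic zero

Let $F$ have characteristic zero. We descend from $\overline F$ to $F$ by an argument of Harder–Narasimhan type. Given a subspace $U\subset X\otimes\overline F$ and $\delta>0$, put
$$\phi_\delta(A)=\mathbb E_\sigma\dim(\sigma U\cap A)-\delta\dim A,$$
the average being over the Galois conjugates of $U$. This function of the subspace $A$ is supermodular. It therefore has a largest maximiser $A_\delta$, which is Galois-stable and so defined over $F$. Since $\phi_\delta(A_\delta)\ge0$, we have $\dim A_\delta\le\delta^{-1}\dim U$.

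**Lemma 4.** *Let $V'\subset V$ be an $F$-subspace of codimension $u_0$, and let $V''\subset V'$ be an $\overline F$-subspace of codimension $u$ in $V'$. Suppose that $W$ has defect $t$ on all subspaces of codimension at most $u_0+u/\delta+4u$. Let $A$ be an $F$-space of cubic forms with $h_W(\Gamma|_{V''})\le\rho$ for all $\Gamma\in A\otimes\overline F$.*

*Then there are an $F$-subspace $V_1'$ of codimension at most $u/\delta$ in $V'$, and an $\overline F$-subspace $V_1''$ of codimension at most $24\delta u$ in $V_1'$, on which all these forms have $h_W\ll t+\rho$.*

*Proof.* Let $U\subset V'^*$ be the annihilator of $V''$, and let $V_1'$ be the kernel of $A_\delta$. By maximality, a subspace of dimension $d$ modulo $A_\delta$ meets $\sigma U$, modulo $A_\delta$, in dimension at most $\delta d$ on average. So we can successively choose four conjugates of $V''$ whose overlap in $V_1'$ is at most $6\delta u$. Now apply Lemma 2. ∎

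**Lemma 5.** *Let $W$ be $K$-regular with $K\ge4000$, and let $V'$ be an $F$-subspace of codimension $u_0$. Let $A\subset E$ be an $F$-subspace with $h_W(\Gamma_\alpha|_{V'})\le\rho$ for all $\alpha\in A\otimes\overline F$. Then $A$ is reducible at cost $(u_0+O(\rho_1),O(\rho_1))$, where $\rho_1=\rho+u_0/K$.*

*Proof.* Use Lemma 1 with $R=2u_0+800\rho_1$, and replace $W$ by $W_1$. The bound $\rho$ becomes at most $4\rho_1$.

Let $\Gamma$ be the generic member of $A$, defined over $F(t_1,\dots,t_{\dim A})$. Over this field apply Lemma 4 repeatedly, with $\delta=1/48$ and $t=\rho=0$. Each application halves $u$, so we arrive at an identity
$$\sum_it_iC_i=\sum_{j\ll\rho_1}l_jq_j+Q_{\lambda x}(x)\quad\text{on }V',$$
with $l_j$ linear, $q_j$ quadratic, and all coefficients rational in the $t_i$. Differentiate with respect to $t_i$ and specialise to a general $F$-point. Each $C_i$ then lies in the ideal generated by $W$ and the specialised $l_j,q_j$. ∎

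**Lemma 6.** *Let $N\ge k+r+2$. If $W$ is $m$-stable, it is $cm/\log^2N$-regular. If moreover $m\ge C\log^2N$ and $E$ is $m'$-stable, then $E$ is $cm'/\log^2N$-regular.*

*Proof.* Suppose that $\{\alpha:h_W(\Gamma_\alpha)\le\rho\}$ has dimension $s\ge1$. Its points satisfy $C_\alpha=\sum_{j\le\rho}l_jq_j+Q_{\lambda x}(x)$. Linearising this equation and using generic smoothness, we find an $s$-dimensional $\overline F$-subspace $U\subset E\otimes\overline F$ on which $h_W\le2\rho$.

The number $\max\phi_\delta$ is at least $s/2$ for $\delta\le1/(2N)$, and is $0$ for $\delta=1$. When $\delta$ is doubled it drops by at most $\delta\dim A_\delta$. So there is a $\delta\le1$ for which $A=A_\delta$ has $\delta\dim A\gg s/\log N$.

For any $A'\subset A$, maximality gives a $\sigma$ such that $\sigma U\cap A$ spans at least a proportion $\delta$ of $A/A'$. Hence $A$ is a sum of $O(\delta^{-1}\log N)$ spaces $\sigma U\cap A$. All its members thus have $h_W\ll(\rho/s)\dim A\,\log^2N$. Lemma 5 and stability now give $m'\ll(\rho/s)\log^2N$.

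For $W$ the argument is the same, with Lemma 3 in place of Lemma 5. ∎

## 5. Regularity over $\mathbb F_p$

Tangent spaces do not count points over small fields. We use additive relations instead.

**Lemma 7.** *Let $0<\varepsilon\le1$, $N\ge N_0(\varepsilon)$ and $k+r\le N$. A system over $\mathbb F_p$ in which $W$ and $E$ are $N^{2\varepsilon}$-stable is $N^\varepsilon$-regular.*

*Proof.* We treat $E$ first. Suppose that $\Sigma=\{\alpha:h_W(\Gamma_\alpha)\le\rho\}$ has size $s>\rho N^{-\varepsilon}$. Then $\Sigma\ne\{0\}$, so stability gives $\rho\ge N^{2\varepsilon}$. Hence $s>N^\varepsilon$, and also $\rho<N^2$.

Put $\eta=\varepsilon/5$ and choose $j_0$ to maximise $j^{\eta-1}\log_p|j\Sigma|$, where $j\Sigma$ is the $j$-fold sumset. Write $A=j_0\Sigma$, $S=\log_p|A|$ and $R=j_0\rho$. Then $h_W\le R$ on $A$, and
$$\log_p|jA|\le j^{1-\eta}S,\qquad S\ge s,\qquad R\le N^{2\eta+\varepsilon}S.$$
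We shall find $p^{S/2}$ elements of $A$ whose span is reducible at a cost with $u+v\le N^{2\eta}R$. This contradicts stability.

*A selection principle.* Let $\log^2N\le D\le(\log N)^{O(1)}$ and $j=\lceil(2D^3)^{1/\eta}\rceil$. Call a subset of $A'\subset A$ *large* if its relative density is at least $p^{-S/D^2}$. Suppose that each $\alpha\in A'$ is given a subspace $Y_\alpha$ of codimension at most $b$.

Suppose that restriction to some subspace of codimension at most $2jb$ lowers $\operatorname{codim}Y_\alpha$ by $b/D$ or more for a large set of $\alpha$. Then replace $V$ by that subspace and $A'$ by that set. Repeat for as long as possible, which is at most $D$ times.

Now draw $\alpha_1,\dots,\alpha_{2j}$ independently from $A'$. They form a *relation*, meaning $\alpha_1+\dots+\alpha_j=\alpha_{j+1}+\dots+\alpha_{2j}$, with probability at least $|jA|^{-1}\ge p^{-jS/(2D^3)}$. If each $\alpha_i$ is assigned a non-large set depending on its predecessors, then $j/D$ or more of them land in their sets with probability at most $4^jp^{-jS/D^3}$. This is less than half the previous bound. Applying this both to the drop in codimension and to arbitrary sets, we obtain:

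$(*)$ Let $\mathcal B(\alpha_1,\dots,\alpha_{i-1})\subset A'$ be any sets. Suppose that every relation whose $Y_{\alpha_i}$ have overlap at most $3jb/D$ satisfies $\alpha_i\in\mathcal B(\alpha_1,\dots,\alpha_{i-1})$ for at least $j$ indices. Then one of these sets is large.

*A separation principle* (compare [10]). Let $\pi_i:V_*\to X_i$ be linear maps whose joint image in $\bigoplus X_i$ has codimension $\omega'$. Put
$$X_i'=\pi_i\Big(\bigcap_{l<i}\ker\pi_l\Big)\cap\pi_i\Big(\bigcap_{l>i}\ker\pi_l\Big).$$
Then $\sum\operatorname{codim}X_i'\le2\omega'$. An identity $\sum_iM_i(\pi_iy,\pi_iz)=0$ between bilinear forms forces each $M_i$ to vanish on $X_i'$.

*Halving the invariant.* We keep a current subspace $V$, a space $W^+$ of forms on $V$ containing the restrictions of $W$, and a set $A'\subset A$ on which $h_{W^+}\le a$, where $a\ge1$. We shall replace $a$ by $a/2$ in three steps.

Say that $\alpha$ has *type $\tau$* if there are subspaces $Y_\alpha\subset V_\alpha\subset V$ with the following property. On $V_\alpha$ we have $\Gamma_\alpha=\lambda_\alpha\cdot B+\Gamma'_\alpha$, where $\lambda_\alpha$ takes values in $W^+$ and $\Gamma'_\alpha$ vanishes whenever $\tau$ of its arguments lie in $Y_\alpha$. Initially the type is $3$, with $V_\alpha=V$ and $\operatorname{codim}Y_\alpha\le b=a$.

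Put $\beta=a/20$. Each step lowers the type by one, raises $\operatorname{codim}V_\alpha$ by at most $3\beta$, and multiplies $b$ by $3j$. Type $0$ then gives $h_{W^+}\le a/2$.

At the start of a step, restrict $V$ until $W^+$ is $N^\eta$-stable, discarding the forms that become zero. Then prepare $(*)$ with $D=60b/a+\log^2N$. Consider a relation with overlap $\omega\le3jb/D\le j\beta$, and write $Y_i,V_i,\Gamma_i'$ for its data. We have $\sum\pm\Gamma_i'=\lambda\cdot B$ on $\bigcap V_i$. Put $Y=\ker\lambda\cap\bigcap Y_i$.

If $\tau=3$, the forms in $\lambda(\bigcap Y_i)$ vanish on $Y$. If $\tau\le2$, so do all forms in the image of $\lambda$. Since we have only lost codimension $a(\log N)^{O(1)}$, stability bounds the dimension of these spaces by $\beta$. In particular $\operatorname{codim}Y\le3jb$.

Let $\tau=3$. The rule $x\mapsto\Gamma_i'(x,\cdot,\cdot)|_Y$ defines a map $M_i$ from $V/Y_i$ to the bilinear forms on $Y$ modulo $W^+$. The map $\bigoplus\pm M_i$ kills the image of $V$, so the images of all the $M_i$ together span at most $\omega$ dimensions. For at least $j$ indices, the image of $M_i$ therefore has dimension at most $\beta$ modulo those of its predecessors.

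For such $i$, let $W'$ be spanned by the forms $\Gamma_l'(x,\cdot,\cdot)$ with $l<i$ and $x$ in a fixed complement of $Y_l$. This space depends only on the predecessors and has dimension at most $2jb$. On a subspace containing $Y_i$, of codimension at most $\beta$, there is a linear map $\lambda'$ into $W^++W'$ which vanishes on $Y_i$ and satisfies $\Gamma_i'(x,\cdot,\cdot)=B_{\lambda'x}$ on $Y$. Thus $\alpha_i$ has type $2$ relative to $W^++W'$, with $Y$ as its new $Y_\alpha$. By $(*)$, one choice of $W'$ serves for a large set of $\alpha$. We add it to $W^+$.

Let $\tau\le2$. Apply the separation principle to $V_*=\ker\lambda$ and $X_i=V_i/Y_i$, for which $\omega'\le\omega+\beta$. Use the identity $\sum\pm\Gamma_i'(x,\cdot,\cdot)=0$, with $x\in Y$ if $\tau=2$ and $x\in V_*$ if $\tau=1$. For at least $j$ indices we have $\operatorname{codim}X_i'\le3\beta$. On the preimage of $X_i'$, the form $\Gamma_i'$ then has type $\tau-1$ with respect to $Y$. By $(*)$, a large set of $\alpha$ has type $\tau-1$ with the stated bounds.

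*Conclusion.* After $O(\log N)$ steps we reach $a<1$. Each step lowers $\log_p|A'|$ by at most $2S/\log^2N$, so $p^{S/2}$ elements remain.

We have added $v\le R(\log N)^{O(1)}$ forms, and the selections have cost a codimension of the same order. If $u$ is the total codimension, then at most $v+uN^{-2\varepsilon}$ dimensions of $W^+$ were ever discarded. Stabilisation costs at most $N^\eta$ for each of them. Hence $u+v\le N^{2\eta}R$, as required.

For $W$, take $Y_\mu=\ker B_\mu$. The selection and separation principles halve the rank on a large set in a single step, and we conclude in the same way. ∎

## 6. Gauß sums relative to quadratic forms

Let $Q=(Q_1,\dots,Q_k)$ be integer-valued quadratic forms on $\mathbb Z_p^n$, with polar form $B$. We assume that the reduction $W$ of $B$ modulo $p$ is $K$-regular.

The *Gram data* of $x_1,\dots,x_J\in\mathbb Z_p^n$ are the values $Q(x_u)$ and $B(x_u,x_v)$, for $u<v$, modulo $p^a$. A *Gram event* is a non-empty event determined by them. In this section constants may depend on $a$ and $J$, and $K\ge K_0$.

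We often use the following *digit principle*. If the leading $p$-adic digit of every non-zero difference of elements of $\mathcal A\subset(\mathbb Z/p^a)^k$ lies in a set $\Sigma\ni0$, then $|\mathcal A|\le|\Sigma|^a$.

Let $\iota(\mu)$ be the length of the image of $B_\mu$ modulo $p^a$. It is subadditive, and is at least the $h$-invariant of the leading digit of $\mu$. So at most $p^{2aR/K}$ values of $\mu$ have $\iota(\mu)\le R$. A character of the Gram data with coefficients $\mu_{uv}$ is a quadratic Gauß sum, of mean at most $p^{-\max\iota(\mu_{uv})/2}$ in modulus. Summing over characters gives:

**(G)** The Gram data are equidistributed, with relative error $O(p^{-ch_{\min}})$. Conditionally on some of the entries, a non-trivial character of the others has mean $O(p^{-\max\iota(\mu_{uv})/4})$.

Here $h_{\min}$ refers to $W$ alone.

**Lemma 8.** *Let $\Gamma$ be a symmetric trilinear form modulo $p$. For $i=1,2,3$ let $f_i$ be a function of $x_1,\dots,x_J$ which is bounded by $1$ and independent of $x_i$. Conditionally on any Gram event,*
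$$\big|\mathbb E\,f_1f_2f_3\,e(\Gamma(x_1,x_2,x_3)/p)\big|\le p^{1-c\,h_W(\Gamma)}.$$

*Proof.* We may prescribe all the Gram data. Suppose that the mean is at least $p^{-\rho}$, where $\rho\ge1$. We must show that $h_W(\Gamma)\ll\rho$.

Call a quantity *dense* if it is at least $p^{-C\rho}$, and *negligible* if it is at most $p^{-cK_0\rho}$. Here $c$ and $C$ do not depend on $K_0$, which is chosen last. Apply Lemma 1 with $R=K_0\rho$, and absorb the conditions on the at most $\rho$ omitted forms into the $f_i$. The mean remains dense, and the error in (G) is now negligible.

*Step 1: differencing.* The normalised indicator of the event is a product of factors, each involving at most two variables. Apply the Cauchy–Schwarz inequality three times, doubling $x_1,x_2,x_3$ in turn and using as weight the factors free of the doubled variable, as in [4]. We find that $\mathbb E\,\nu^*e(\Gamma(\Delta_1,\Delta_2,\Delta_3)/p)$ is dense. Here $\Delta_i=x_i'-x_i$, and $\nu^*$ is the normalised indicator which prescribes all Gram data of the enlarged tuple except the $B(x_i,x_i')$.

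In terms of the $x_u$ and $\Delta_i$, the new conditions fix each $B(x_u,\Delta_i)$ in terms of $Q(\Delta_i)$, and impose $B(\Delta_i,\Delta_j)\equiv0$ for $i\ne j$. Let $\Omega$ be the set of pairwise $B$-orthogonal triples modulo $p$, and let $\nu$ be the conditional expectation of $\nu^*$ given $\Delta$ modulo $p$. Then $\nu$ is supported on $\Omega$.

Compute $\mathbb E\nu^2$ from two copies $(x,\Delta)$ and $(\tilde x,\Delta+p\Delta')$. Each condition solves for a separate Gram entry, except that the three orthogonality conditions of the second copy determine $B(\Delta_i,\Delta_j')$ only modulo $p^{a-1}$. By (G) we get
$$\mathbb E\nu=1,\qquad\mathbb E\nu^2=p^{3k},\qquad\mathbb P(\Omega)=p^{-3k},$$
up to negligible relative errors. So $\nu-p^{3k}1_\Omega$ is negligible in $L^1$, and $p^{3k}\mathbb E\,1_\Omega e(\Gamma/p)$ is dense.

From now on we work in $V=\mathbb F_p^n$. By orthogonality, the set
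$$\mathcal Z=\{(x,\mu;y,\mu'):B(x,y)=0,\ \Gamma(x,y,\cdot)+B_\mu(y,\cdot)+B_{\mu'}(x,\cdot)=0\}$$
has $|\mathcal Z|\ge p^{2n-k-C\rho}$. For fixed $(x,\mu)$, its fibre is a linear space.

*Step 2: generic tuples.* Put $R_x=\{B_\mu(x,\cdot):\mu\in W\}$, and let $x^\perp$ be its kernel. Call a tuple of at most eight vectors *generic* if its spaces $R_x$ are independent of dimension $k$, and if on $V_0=\bigcap x^\perp$ the sum
$$\sum_{\mu\ne0}p^{-h(B_\mu|_{V_0})/3}$$
is negligible. The latter implies that $W$ has defect $0$ on $V_0$.

Conditionally on any Gram event, a tuple is generic with all but negligible probability. Indeed, the probability of a given relation among the $R_x$ is the mean of a character involving one extra vector. Similarly, $\mathbb E\,p^{-\operatorname{rk}(B_\mu|_{V_0})}$ is at most a constant times the mean of $e(B_\mu(y,z)/p)$ with $y,z$ conditioned to lie in $V_0$. Now use (G) and the inequalities of Jensen and Markov.

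*Step 3: fixing a vector* (compare Lampert [12]). For generic $x$, the fibre over $(x,\mu)$ has $p^{n-k-\varrho}$ elements, where $\varrho$ is the rank of $\Gamma(x,\cdot,\cdot)+B_\mu$ on $x^\perp$. If $\mu_0$ minimises $\varrho$, then any other $\mu$ has $\varrho\ge h(B_{\mu-\mu_0}|_{x^\perp})/2$. Call $(x,\mu)$ *good* if $x$ is generic and $\varrho\le C\rho$. Each $x$ has at most one good lift. For suitable $C$, both halves are good for all but a proportion $10^{-6}$ of $\mathcal Z$.

Hence a dense set of vectors $y_0$ have a good lift whose fibre is $99.9\%$ good. That fibre is the graph of a linear map $\lambda_1:V_1\to W$, where $V_1$ has codimension $O(\rho)$ in $y_0^\perp$. After discarding a negligible set of $y_0$, the tuple $(y_0,x_1,x,x')$ is generic for all but a negligible proportion of $x_1,x,x'\in V_1$.

Put $\Gamma_1(x,y,z)=\Gamma(x,y,z)+B_{\lambda_1x}(y,z)$. For each good $x\in V_1$ there is a linear map $\lambda^x$ with
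$$\Gamma_1(x,y,\cdot)=B_{\lambda^xy}(x,\cdot)$$
for all $y$ in a subspace of codimension $O(\rho)$ in $x^\perp$.

Fix $x_1$ in a suitable half of $V_1$, and write $\lambda=\lambda^{x_1}$, with domain $V_2\subset x_1^\perp$. For $99\%$ of $x\in V_1$, both $x$ and $x+x_1$ are good and $R_x,R_{x_1}$ are independent. Additivity of $\Gamma_1$ then gives $\lambda^x=\lambda$ on a subspace of codimension $O(\rho)$ in $x^\perp\cap V_2$. For these $x$, the form
$$M_x(y,z)=\Gamma_1(x,y,z)-B_{\lambda y}(x,z)-B_{\lambda z}(x,y)\qquad(y,z\in V_2)$$
has image inside $R_x|_{V_2}$, up to $O(\rho)$ dimensions.

Suppose that $x,x',x+x'$ all have this property and that $(x_1,x,x')$ is generic. Then the images of $M_x$, $M_{x'}$ and $M_x+M_{x'}$ meet pairwise in dimension $O(\rho)$. The first two images are nearly independent, so the image of the sum contains both, up to $O(\rho)$ dimensions. Hence $\operatorname{rk}M_x\ll\rho$. This holds for more than half of $V_1$, and therefore for all of $V_1$ by subadditivity.

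By Lemma 3, $M_x(y,z)=0$ for $x,y,z$ in a subspace $V_3$ of codimension $O(\rho)$ in $y_0^\perp\cap x_1^\perp$. Put $\delta=\lambda+\lambda_1$. The symmetry of $\Gamma$ gives $B_{\delta x}(y,z)=B_{\delta y}(x,z)$ on $V_3$. So $\delta(V_3)$ vanishes on $\ker\delta$, and $\operatorname{rk}\delta\ll\rho$. Thus $h_W(\Gamma|_{y_0^\perp\cap x_1^\perp})\ll\rho$.

This holds for a dense set of orthogonal pairs $(y_0,x_1)$. Choose four of them which are jointly generic, and apply Lemma 2. ∎

## 7. The $p$-adic densities

In addition to $Q$, let $g=(g_1,\dots,g_r)$ be integer-valued polynomials of degree at most $3$ on $\mathbb Z_p^n$, with polar forms $\Gamma_\alpha$. Then $6g$ has integral coefficients. Assume that the resulting system modulo $p$ is $K$-regular.

**Lemma 9.** *Let $\varphi_\beta=\varphi_0+\beta\cdot\varphi$, for $\beta\in p^{-a}\mathbb Z_p^r$, be polynomials of degree at most $3$ in $x\in(\mathbb Z_p^n)^J$. Suppose that, for some $e_1,e_2,e_3\in\mathbb Z^J$, the polar form of $\beta\cdot\varphi$ at the points $e_i\otimes y_i$ is $\Gamma_\beta(y_1,y_2,y_3)$. Let $\sigma(\beta)=|\mathbb E\,e(\varphi_\beta)|$, conditionally on a Gram event.*

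*If $\beta-\beta'\notin\mathbb Z_p^r$ has leading digit $b$, then*
$$\sigma(\beta)\sigma(\beta')\le p^{1-c\,h_W(\Gamma_b)}.$$
*The $\beta$ with $\sigma(\beta)\ge p^{-R}$ occupy at most $p^{O((R+1)/K)}$ classes modulo $\mathbb Z_p^r$. If $\varphi$ is integer-valued, then $\sum_{\beta\bmod\mathbb Z_p^r}\sigma(\beta)\ll(\max\sigma)^{1/2}$.*

*Proof.* The product is the modulus of the mean of $e(\varphi_\beta(x)-\varphi_{\beta'}(x'))$. Translate both $x$ and $x'$ by $e_1\otimes y_1+e_2\otimes y_2+p^ie_3\otimes y_3$, with uniform $y_1,y_2,y_3$ and a suitable $i\ge0$. The event becomes a Gram event for $(x,x',y)$. The phase becomes $\Gamma_b(y_1,y_2,y_3)/p$ plus terms each missing some $y_i$. So Lemma 8 applies.

The second claim follows by the digit principle. The number of classes is at most $1$ unless $R+1\gg K$, so it is always at most $p^{R/4}$. This gives the last claim. ∎

Let $\mathcal E$ be the event $Q(x)\equiv g(x)\equiv0\pmod{p^a}$. By (G) and Lemma 9, $\mathbb P(\mathcal E)\asymp p^{-a(k+r)}$.

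For $1\le j\le a$ and $\alpha\in\mathbb Z_p^r$, let $D_j(\alpha)$ be the event that $\alpha\cdot\nabla g(x)y\in p^j\mathbb Z_p$ for every $y$ with $B(x,y)\equiv0\pmod{p^a}$. It depends only on $\alpha$ modulo $p^{j+1}$. Put
$$\delta_j(\alpha)=\mathbb E\big[e(\alpha\cdot\nabla g(x)y/p^j)\ \big|\ Q(x)\equiv B(x,y)\equiv0\bmod p^a\big].$$
Lemma 9 applies to this family, with $e_1=e_2=(1,0)$ and $e_3=(0,1)$.

Detect the congruence $g\equiv0$ by characters. As the average over $y$ is non-negative, each resulting term is at most $\delta_j(\alpha)$. The last claim of Lemma 9 therefore gives
$$\mathbb P(D_j(\alpha)\mid\mathcal E)\ll\delta_j(\alpha)^{1/2}.\tag{7.1}$$
In the same way, with $y$ unrestricted, (G) gives
$$\mathbb P(B_\mu(x,\cdot)\equiv0\bmod p\mid\mathcal E)\ll p^{-h(B_\mu)/8}\qquad(\mu\in\mathbb F_p^k).\tag{7.2}$$

**Lemma 10.** *Let $K\ge K_0$. The affine zero locus of a $K$-regular system in characteristic zero has pure dimension $n-k-r$. The points where the Jacobian has rank less than $k+r$ have codimension at least $ch_{\min}\ge1$ in it.*

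*Proof.* Regularity is a constructible condition, so we may work over a number field. At all large primes of degree one, the reduction is $K/2$-regular and $h_{\min}$ does not decrease. Take $a=j=1$, and sum (7.1) and (7.2) over the non-zero $\alpha$ and $\mu$. There are $O(p^{n-k-r-ch_{\min}})$ singular zeros modulo $p$. The Lang–Weil estimate at completely split primes bounds the dimension of the singular set. Every component of the zero locus has dimension at least $n-k-r$, so is generically non-singular. ∎

**Lemma 11.** *If $K=N^\varepsilon$, $k+r\le N$ and $N\ge N_0(\varepsilon)$, then $(Q,g)$ has a non-singular zero in $\mathbb Z_p^n$.*

*Proof.* Put $b=\lceil1/\varepsilon\rceil+3$ and $a=2b+1$. Suppose that half of the points $x\in\mathcal E$ satisfy $D_b(\alpha(x))$ for some primitive $\alpha(x)$.

We show by downward induction that, on a proportion $\gg1$ of $\mathcal E$, the residue of $\alpha(x)$ modulo $p^j$ takes at most $p^{R_j}$ values, where
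$$R_{b+1}=(b+1)r,\qquad R_j\ll(R_{j+1}+1)/K.$$
Given this for $j+1$, discard the rare residues, so that each remaining one has conditional probability $\gg p^{-R_{j+1}}$. By (7.1) it has $\delta_j\gg p^{-2R_{j+1}}$, and Lemma 9 gives the claim for $j$.

For large $N$ we reach $R_2\le1$. So some primitive $\alpha$ has $\delta_1(\alpha)\gg p^{-2}$. By Lemma 9 this means $h_W(\Gamma_\alpha)\ll1$, which is impossible.

Using also (7.2), we find $x\in\mathcal E$ at which $\nabla Q$ is surjective modulo $p$ and no primitive $\alpha$ satisfies $D_b(\alpha)$. Then $\nabla g(x)$ maps $\ker\nabla Q(x)$ onto a lattice containing $p^{b-1}\mathbb Z_p^r$. The image of the Jacobian of $(Q,6g)$ therefore contains $p^b\mathbb Z_p^{k+r}$, and Hensel's lemma applies. ∎

It remains to construct a model with regular reduction. We vary the lattice of variables and the lattice of admissible quadratic forms together.

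**Lemma 12.** *Let $0<\varepsilon\le1$, $N\ge N_0(\varepsilon)$ and $k+r\le N$. An $N^\varepsilon$-regular system of forms over $\mathbb Q_p$ has a non-singular zero.*

*Proof.* Put $K=N^\varepsilon$, $m=N^{2\varepsilon/5}$ and $M=\lceil3m\rceil$. We regard $W$ and $E$ as spaces of forms. Let $W_0$ and $E_0$ be their lattices of forms with integral coefficients.

For a lattice $L\subset\mathbb Z_p^n$, let $\mathcal Q(L)$ be the integer-valued quadratic forms on $L$, and $\mathcal I(L)$ the integer-valued polynomials of degree at most $3$. A *model* is a pair $(L,\mathcal N)$, where $\mathcal N$ is a module of quadratic forms containing $W+\mathcal Q(L)$ with finite index. Put $\mathcal N_3=\mathcal I(L)+L^*\mathcal N+\mathcal N$. Writing $[\cdot:\cdot]$ for the length of a quotient, define the *cost* to be
$$[\mathbb Z_p^n:L]+M\big([\mathcal N:W+\mathcal Q(L)]-[W\cap\mathcal Q(L):W_0]\big)-M^2[E\cap\mathcal N_3:E_0].$$
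By the theory of elementary divisors, $\mathcal Q(L)$ has a basis which includes a basis of $W\cap\mathcal Q(L)$ and further forms $Q_1',\dots,Q_{v_0}'$ such that
$$\mathcal N=W+\mathcal Q(L)+\sum_j\mathbb Z_pq_j,\qquad q_j=p^{-\nu_j}Q_j',\quad\nu_j\ge1.$$

*The cost is bounded below.* First, a limit $\Gamma$ of forms with $h_W\le\rho$ has $h_W(\Gamma)\le2\rho$. To see this, pass to $W_1$ by Lemma 1 with $R=4\rho$, and let the subspaces converge. The map $\lambda\mapsto\lambda\cdot B$ is injective on the limiting subspace, so the maps $\lambda$ stay bounded.

Let $u(\theta)$ count the elementary divisors of $L$ exceeding $p^\theta$, and let $v(\theta)$ count the $\nu_j>\theta$. There is a subspace $V_\theta$ of codimension $u(\theta)$ with $p^\theta(V_\theta\cap\mathbb Z_p^n)\subset L$. A form in $p^{10\theta}\mathcal Q(L)$ is divisible by $p^{8\theta}$ on $V_\theta\cap\mathbb Z_p^n$. Similarly, a cubic form in $p^{10\theta}\mathcal N_3$ is congruent modulo $p^{6\theta-1}$ to one with $h_W\le u(\theta)+v(\theta)$.

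By compactness of Grassmannians and regularity, the following holds once $\theta$ is large in terms of the system. At most $2(u(\theta)+v(\theta))/K$ elementary divisors of $(W\cap\mathcal Q(L))/W_0$, or of $(E\cap\mathcal N_3)/E_0$, exceed $p^{10\theta}$. Sum over $\theta$. Both lengths are
$$\ll\Big([\mathbb Z_p^n:L]+\sum\nu_j\Big)\big/K,$$
up to an additive constant depending on the system. Since $M^2=o(K)$, a model of least cost exists. We fix one.

Replacing $\mathcal N$ by $p\mathcal N+\mathcal Q(L)$ saves $Mv_0$ and loses at most $M^2r$. Hence $v_0\le Mr$.

*The associated system.* Write the members of a basis of $E\cap\mathcal N_3$ as
$$\sum_j(l_{ij}+c_{ij})q_j+g_i$$
modulo the ideal of $W$, with $l_{ij}\in L^*$, $c_{ij}\in\mathbb Z_p$ and $g_i\in\mathcal I(L)$. Let $Y_1,\dots,Y_{v_0}$ be split quadratic forms of rank at least $N^{10}$, in disjoint sets of new variables. Consider the system
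$$\text{a basis of }W\cap\mathcal Q(L),\qquad Q_j'-p^{\nu_j}Y_j,\qquad G_i=\sum_j(l_{ij}+c_{ij})Y_j+g_i.$$
A non-singular zero of it yields one of the original system. It has at most $N^2$ equations. By Lemmas 7 and 11, it suffices to show that its reduction is $m$-stable.

We compare with models $(L',\mathcal N')$, where $L'\subset L$ and $\mathcal N'$ is generated by $\mathcal N$, $\mathcal Q(L')$ and $v'$ further forms in $p^{-1}(\mathcal N+\mathcal Q(L'))$. The bracket in the cost then grows by at most $v'-[\mathcal N\cap\mathcal Q(L'):\mathcal Q(L)]$, and $\mathcal N_3$ does not shrink.

Suppose that $d$ independent reduced bilinear forms vanish on a subspace of codimension $u$. The corresponding quadratic forms on $L$ are divisible by $p$ on a sublattice $L'$ with $[L:L']\le u+d$; the extra $d$ is needed for $p=2$. Their quotients by $p$ lie in $\mathcal N\cap\mathcal Q(L')$. So $Md\le u+d$, and $u\ge md$.

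Suppose next that a subspace $A$ of the reduced cubics is reducible at cost $(u,v)$, with $u+v<m\dim A$. Let $V'$ and $W'$ witness this, and let $L'$ be the preimage of $V'\cap(L/pL)$.

For $\alpha\in A$ and $x\in L'$, the polar form of $\sum_jl_{\alpha j}(x)Y_j$, restricted to the part of $V'$ in the new variables, differs from a member of $W'$ by rank at most $2v$. Any $v+1$ independent vectors $(l_{\alpha j}(x))_j$ modulo $p$ would thus give a non-trivial combination of the $Y_j$ of rank at most $2v(v+1)+2u<N^{10}$. So these vectors span at most $v$ dimensions. We adjoin to $\mathcal N$ the corresponding combinations of the $q_j/p$, at most $v$ in number.

After at most $v$ more linear conditions, a basis of $W'$ lifts to integer-valued quadratic forms on $L'$. We adjoin their quotients by $p$.

Now let $\alpha$ run over lifts of a basis of $A$. Subtract from $g_\alpha$ suitable linear multiples of these lifts, of the $Q_j'$ and of $W\cap\mathcal Q(L)$, so that its polar form vanishes modulo $p$ on $L'$. In the binomial basis, the result is $pg'+q'+l'$. Here $g'\in\mathcal I(L')$, the form $q'$ is quadratic, $l'$ is linear with $2l'$ integral, and $q'+l'$ is integer-valued. At a further cost of length $2$ we make $l'$ divisible by $p$ on $L'$. We adjoin $q'/p$ and $\sum_jc_{\alpha j}q_j/p$.

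The cubic form belonging to $\alpha$ now lies in $p\mathcal N_3'$. Minimality gives
$$M^2\dim A\le u+v+2\dim A+2M(v+\dim A),$$
which contradicts $u+v<m\dim A$. ∎

## 8. The circle method

We now prove Theorem 3, assuming as we may that the forms are integral. Put $K=N^\varepsilon$. Implied constants may depend on the system, except those in exponents and in bounds for $h$-invariants, which are absolute.

We write $X\lesssim Y$ for $X\le P^{o(1)}Y$. Gaussian sums of length $H$ may be truncated at $HP^{o(1)}$, and we suppress the resulting errors, which are smaller than every power of $P$. Modulo all large primes the system is $K/2$-regular.

### 8.1. Theta functions

Let $w(x)=e^{-\pi|x|^2}$. For a lattice $\Lambda\subset\mathbb Z^n$ of rank $d$, put
$$\Theta_\Lambda(H;\xi)=\sum_{v\in\Lambda}w(v/H)e(\xi\cdot v)=\frac{H^d}{\det\Lambda}\sum_{v^*\in\Lambda^*}w(H(v^*+\xi)),$$
where $\xi$ is projected to the span of $\Lambda$. Thus $0\le\Theta(H;\xi)\le\Theta(H;0)$, and the sum over a translate of $\Lambda$ within its span has modulus at most $\Theta(H;\xi)$. The dual expression also gives the following inequalities, which are familiar from the theory of lattice Gaussians (see [15]):
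$$\Theta(H;\xi)\le M^d\,\Theta(H/M;q\xi)\qquad(q\in\mathbb Z,\ 1\le q\le M),\tag{8.1}$$
$$\Theta(H;\xi)\,\Theta(H;\xi')\ll\Theta(H/\sqrt2;\xi-\xi')\,\Theta(H/\sqrt2;0),\tag{8.2}$$
$$\Theta_{\ker\psi}(H;\xi)\gg(HH')^{-k'}\,\Theta_\Lambda(H;\xi).\tag{8.3}$$
In (8.3), $\psi:\Lambda\to\mathbb Z^{k'}$ is linear of norm at most $H'$, and $HH'\ge1$.

For (8.1), keep only the dual vectors divisible by $q$. For (8.2), use the parallelogram law. For (8.3), write the left side as $\int\Theta_\Lambda(H;\xi+\mu\psi)\,d\mu$, keep $|\mu|\le1/(HH')$, and use $w(y+z)+w(y-z)\ge2w(y)w(z)$. Inequality (8.1) will play the role of Davenport's Shrinking Lemma.

Lengths are called *balanced* if they lie between a fixed positive power of $P$ and $O(P)$, and each is at most the square of any other. Given a graph with balanced lengths $H_v$ at its vertices, put
$$\langle f\rangle=\prod_vH_v^{-n}\prod_{\text{edges }uv}(H_uH_v)^k\sum_{B(x_u,x_v)=0\text{ on edges}}f(x)\prod_vw(x_v/H_v).$$
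We need two averages. The first is
$$G(\mu;H,H')=(HH')^{-n}\sum_{x,y}w(x/H)w(y/H')e(B_\mu(x,y)).$$
If functions of $x$ and of $y$ bounded by $1$ are inserted, the sum is $O(G^{1/2})$ by Cauchy–Schwarz.

For the second, take the complete tripartite graph with $J$ vertices of length $H_i$ in the $i$-th part. Let $x_i$ be the first vertex of that part, and put $Z_J(\mathbf H;\alpha)=\langle e(\Gamma_\alpha(x_1,x_2,x_3))\rangle$. With two parts fixed, the sum over the third is $\Theta_\Lambda(\xi)\Theta_\Lambda(0)^{J-1}\ge0$ for some $\Lambda$ and $\xi$.

### 8.2. Level sets

**Lemma 13.** *For balanced lengths and fixed $\kappa>0$,*
$$\operatorname{meas}\{\mu:G(\mu)\ge P^{-\kappa}\}\lesssim(HH')^{-k}P^{C\kappa\log N/K},\tag{8.4}$$
$$\operatorname{meas}\{\alpha:Z_2(\alpha)\ge P^{-\kappa}\}\lesssim(H_1H_2H_3)^{-r}P^{C\kappa\log N/K}.\tag{8.5}$$

*Proof.* Fix a small $\delta>0$. Repeatedly divide the largest current length $H$ by a new prime $\ell_i\asymp H^{1/10}$, until all lengths are at most $P^\delta$. Write $\ell_i=P^{\theta_i}$, $d_i=\ell_1\cdots\ell_{i-1}$ and $q=\prod\ell_i$. The $\theta_i$ decrease geometrically, and $q$ is within $P^{3\delta}$ of the product of the original lengths.

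Let $\mathcal A$ be the intersection of the level set with a coset of the $q$-torsion of the torus. We claim the following whenever $\theta_i\ge\kappa/(NK)$:

$(\dagger)$ If $\alpha,\alpha'\in\mathcal A$ and $d_i(\alpha-\alpha')=b/\ell_i$, then $b$ has $h$-invariant $O(1+\kappa/\theta_i)$ modulo $\ell_i$.

Granting this, consider multiplication by $\ell_i$ on $d_i\mathcal A$. It is injective for $\theta_i\ge C\kappa/K$. For the next $O(\log N)$ indices, its fibres have at most $P^{O(\kappa/K)}$ elements by regularity. For $\theta_i<\kappa/(NK)$ we use the trivial bound $\ell_i^N$. So $|\mathcal A|\le P^{O(\kappa\log N/K)}$. Averaging over cosets and letting $\delta\to0$ proves the lemma.

For $G$, (8.1) shows that $G(d_i\mu)\ge P^{-\kappa}$ at the current lengths. Applying (8.2) in each variable gives $G(b/\ell_i)\gg P^{-2\kappa}$, with the lengths divided by $\sqrt2$. Since $G(b/\ell_i)\ll\ell_i^{-h(B_b)/2}$, this proves $(\dagger)$, and hence (8.4).

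It follows that
$$\int G(\mu)^{\sigma}\,d\mu\lesssim(HH')^{-k}\qquad(\sigma\ge2C\log N/K).\tag{8.6}$$
Detect the condition on each edge of a graph by an integral. The integrand is $O(G(\mu_{uv})^{1/2})$ for every edge $uv$, and so is bounded by the geometric mean of these quantities. For graphs with $O(\log N)$ edges we obtain
$$\langle1\rangle\lesssim1,\qquad\langle e(B_\mu(x_u,x_v))\rangle\lesssim G(\mu)^{1/4}\quad\text{if $uv$ is not an edge}.\tag{8.7}$$

We prove $(\dagger)$ for $Z_2$ in three steps.

*Shrinking.* Fix the first two parts. The lattice $\Lambda$ for the third has rank $n-4k+t'$ with $t'\ge0$. By (8.3), $\Theta_\Lambda(H_3;0)\gtrsim H_3^{n+t'}(H_1H_2H_3^2)^{-2k}$.

Put $j=\lceil\log N\rceil$, and apply (8.7) with $j$ more vertices in the third part. This shows that the terms with $t'>t$ contribute $\lesssim H_3^{-(t+1)j}$. On the other terms we use (8.1). Thus, if the lengths stay balanced,
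$$Z_2(\mathbf H;\alpha)\le M^{2t}Z_2(H_1,H_2,H_3/M;q'\alpha)+P^{o(1)}H_3^{-(t+1)j}\qquad(1\le q'\le M).\tag{8.8}$$
Suppose that $Z_2(d_i\alpha)\gtrsim P^{-\kappa_i}$ at the current lengths. Use (8.8) with $q'=M=\ell_i$ and $t=\lfloor\kappa_i/(j\theta_i)\rfloor$. We may take $\kappa_{i+1}=\kappa_i$ while $\theta_i>\kappa_i$, and $\kappa_{i+1}\le(1+2/j)\kappa_i$ always. Hence $\kappa_i\ll\kappa$ throughout the range of $(\dagger)$.

*Subtracting.* Write $Z_2(\gamma)Z_2(\gamma')$ as an average over two disjoint tripartite graphs. Add the missing edges between different parts one at a time. By (8.3) each costs a factor $P^{o(1)}$; here we sum over the relevant part of both copies at once, so that all terms are non-negative. Then apply (8.2) in each part in turn. We get
$$Z_2(\mathbf H;\gamma)Z_2(\mathbf H;\gamma')\lesssim Z_4(\mathbf H/\sqrt2;\gamma-\gamma').$$

*Reducing modulo $\ell=\ell_i$.* It remains to prove that
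$$Z_4(b/\ell)\lesssim\ell^{1-c\,h_W(\Gamma_b)}.\tag{8.9}$$
There are $48$ edges. Insert the redundant conditions $B(x_u,x_v)\equiv0\pmod\ell$, and detect the equations by integrals. Then $Z_4=\prod(H_uH_v)^k\int I(\mu)\,d\mu$, where $I(\mu)$ is a Gaussian average containing these congruences and the phase $\Gamma_b/\ell+\sum B_{\mu_{uv}}(x_u,x_v)$.

Splitting all variables into complete residue systems, Lemma 8 gives $I(\mu)\ll\ell^{-48k+1-ch_W(\Gamma_b)}$.

For a second bound, fix an edge $uv$, write $x_u=\ell y+z$ and sum over $y$ first. This sum is bounded by the unshifted theta function. We may now drop the cubic phase, as all terms are non-negative. Expand the congruences in characters $a_{u'v'}$ modulo $\ell$. Each term is $O(G(\ell\mu_{uv};H_u/\ell,H_v)^{1/2})$, and also $O(\ell^{-h(a_{u'v'})/2})$ for every edge $u'v'$. Summing by regularity gives
$$I(\mu)\ll\ell^{-48k}G(\ell\mu_{uv};H_u/\ell,H_v)^{1/4}.$$
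Take a geometric mean of these $49$ bounds and apply (8.6). The powers $\ell^k$ cancel, and (8.9) follows. ∎

### 8.3. The minor arcs

Put
$$S(\alpha)=P^{2k-n}\sum_{Q(x)=0}w(x/P)e(C_\alpha(x)).$$

**Lemma 14.** *We have $|S(\alpha)|^{64}\lesssim Z_2(P,P,P;\alpha/2)$.*

*Proof.* Hölder's inequality with a Dirichlet kernel bounds the fourth power of the sum by $P^{n+o(1)}$ times its $U^2$-sum over parallelograms. Write the vertices as $(x_1\pm x_2\pm x_3)/2$. The conditions are that the $x_i$ are pairwise $B$-orthogonal, that $\sum Q(x_i)=0$, and that $\sum x_i\equiv0\pmod2$. The weight is $\prod w(x_i/P)$ and the phase is $\Gamma_\alpha(x_1,x_2,x_3)/2$.

Detecting the last two conditions by characters, we bound $|S(\alpha)|^4$ by $P^{o(1)}$ times a bounded number of integrals
$$P^{2k}\int|T(\mu)|\,d\mu,\qquad T(\mu)=\Big\langle e(\Gamma_{\alpha/2})\prod_if(x_i)\Big\rangle.$$
The average is over a triangle, and $f(x)$ is $e(Q_\mu(x))$ times a linear phase.

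Apply Cauchy–Schwarz three times, using (8.7), and then $\Theta(\xi)^2\le\Theta(\xi)\Theta(0)$ in each part. This gives $|T|^8\lesssim Z_2(\alpha/2)$.

Alternatively, stop after doubling $x_3$ and fix $v=x_3-x_3'$. The sum over $x_3'$ is a shifted theta function at $B_\mu(v,\cdot)$. So (8.7) gives $|T|^8\lesssim G(\mu;\sqrt2P,P/\sqrt2)$. Take the geometric mean of the two bounds and use (8.6). ∎

Write $\omega=(a/q,\gamma)$ for a pair in $(\mathbb Q/\mathbb Z)^r\times\mathbb R^r$, with $\|\omega\|=q+|\gamma|$, and put $\alpha(\omega)=a/q+\gamma P^{-3}$. Define $\mu(\omega')$ in the same way, with $P^{-2}$. Let $\mathfrak m(\eta)$ be the set of points in either torus which have no such representation of height at most $P^\eta$.

**Lemma 15.** *For $0<\eta\le1/10$ there is $\delta>0$ such that, for $H,H'\asymp P$,*
$$\int_{\mathfrak m(\eta)}|S(\alpha)|\,d\alpha\ll P^{-3r-\delta},\qquad\int_{\mathfrak m(\eta)}G(\mu;H,H')^{1/2}\,d\mu\ll P^{-2k-\delta}.$$

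*Proof.* Put $M=P^{\eta/2}$ and $\kappa=\eta/(10N)$. Suppose that $Z_2(P,P,P;\alpha)\ge P^{-\kappa}$. By (8.8) with $t=0$, each $q\alpha$ with $q\le M$ has $Z_2(P,P,P/M;q\alpha)\gg P^{-\kappa}$.

The gradient of this function is $\lesssim P^3/M$. So the balls of radius $MP^{-3-2\kappa}$ about the points $q\alpha$ lie in its level set for $2\kappa$. By (8.5) two of them meet. Hence some $q\alpha$ with $q\le M$ is within $MP^{-3}$ of $\mathbb Z^r$.

With Lemma 14, this shows that $S$ saves a fixed power of $P$ on $\mathfrak m(\eta)$. Also $\operatorname{meas}\{|S|\ge P^{-\kappa'}\}\lesssim P^{-3r+\kappa'/2}$ for every $\kappa'>0$. Summing over finitely many levels gives the first bound. The second follows in the same way from (8.1) and (8.4). ∎

### 8.4. The major arcs

We have $S(\alpha)=P^{2k}\int U(\alpha,\mu)\,d\mu$, where
$$U(\alpha,\mu)=P^{-n}\sum_xw(x/P)e(C_\alpha(x)+Q_\mu(x)).$$
For $\|\omega\|,\|\omega'\|\le P^{1/10}$, Poisson summation gives $U(\alpha(\omega),\mu(\omega'))=\Phi(\omega,\omega')$, up to an error smaller than every power of $P$. Here $\Phi$ is the usual product of a normalised complete sum and an oscillatory integral. It is independent of $P$.

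The function $w(x/P)e(C_{\alpha(\omega)}(x))$ is a superposition of functions $w(x/2P)e(\xi\cdot x)$, of total mass $O(\|\omega\|^A)$ for some $A=A(n)$. Hence $U(\alpha(\omega),\mu)\ll\|\omega\|^AG(\mu)^{1/2}$, for suitable lengths $\asymp P$.

Apply Lemma 15 to the shell $X<\|\omega'\|\le2X$, with $P=X^{20}$. Summing over shells gives
$$\int_{\|\omega'\|>X}|\Phi(\omega,\omega')|\,d\omega'\ll\|\omega\|^AX^{-\delta}\qquad(X\ge\|\omega\|).$$
So $\Psi(\omega)=\int\Phi(\omega,\omega')\,d\omega'$ converges absolutely. For $\|\omega\|\le P^{1/20}$ we have
$$S(\alpha(\omega))=\Psi(\omega)+O(\|\omega\|^AP^{-\delta}),$$
after decreasing $\delta$. Taking $P$ to be a large power of $X$, Lemma 15 shows in the same way that $\int_{X<\|\omega\|\le2X}|\Psi|\ll X^{-\delta'}$ for some $\delta'>0$. Choosing $\eta$ small, we conclude that
$$P^{3r}\int S(\alpha)\,d\alpha\longrightarrow\int\Psi(\omega)\,d\omega.$$

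Since $\Phi$ is a product, the limit factors as $\mathfrak S\,\mathfrak I$, where $\mathfrak S=\prod_p\chi_p$ converges absolutely. Each factor is an iterated local density. For instance,
$$\chi_p=\lim_i\lim_jp^{ir+jk}\,\mathbb P\big(Q\equiv0\bmod p^j,\ C\equiv0\bmod p^i\big).$$
By the implicit function theorem, each factor is positive in the presence of a non-singular zero. We have such a zero over $\mathbb R$ by hypothesis, and over $\mathbb Q_p$ by Lemma 12.

Finally, regularity gives $k,r\le n/K$, so $n>2k+3r$. This proves Theorem 3. ∎

## 9. The case of totally imaginary fields

*Proof of Theorem 2.* We may assume that $\varepsilon\le1$ and, by adding zero forms, that $r$ is large. Put $m=r^{\varepsilon/2}$ and let $n>m^2r$.

Over $F$, choose a subspace $V\subset F^n$, a space $W$ of quadratic forms on $V$, and a subspace $E_0\subset F^r$ whose cubic forms lie on $V$ in the ideal of $W$. Make the choice which minimises
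$$\operatorname{codim}V+m\dim W+m^2\operatorname{codim}E_0.$$
The minimum is at most $m^2r$, so $V\ne0$ and $\dim W\le mr$.

Let $E$ be a complement of $E_0$. By minimality $W$ and $E$ are $m$-stable. By Lemma 6 the system $(W,E)$ is $K$-regular with $K\gg m/\log^2r$.

Its restriction of scalars to $\mathbb Q$ is geometrically a direct sum of $D$ conjugates, and so is $K/D$-regular. It has a non-singular real zero, because $(W,E)$ has a non-singular complex zero by Lemma 10. Theorem 3, with $N=r^2$, gives a non-trivial zero over $F$. This is a zero of all the original forms.

Each $\mathbb Q_p$ contains a dense imaginary quadratic subfield. Approximating the coefficients and using the compactness of projective space gives the second assertion. ∎

## 10. The case of the rational numbers

We now prove Theorem 1. Let $r$ be large, and put
$$m=r^{3/5}(\log r)^{3/2},\qquad T=r^{4/5}(\log r)^2.$$
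Assume that there are more than $2Tr+r$ variables.

### 10.1. The choice of a presentation

Choose $V,W,E_0$ over $\mathbb Q$ as in Section 9. Choose also maps $\lambda_\alpha:V\to W$, linear in $\alpha\in E_0$, with $C_\alpha(x)=Q_{\lambda_\alpha x}(x)$. For $\mathbf c\in W^*$ put
$$R(\mathbf c)=\{\mathbf c\circ\lambda_\alpha:\alpha\in E_0\}\subset V^*,$$
and let $\varrho$ be its generic dimension. The point of this definition is that, if the vector $Q(x)\in W^*$ is a multiple of $\mathbf c$, the equations from $E_0$ follow from the *linear* equations $R(\mathbf c)$.

We minimise
$$\operatorname{codim}V+m\dim W+2T\operatorname{codim}E_0+T\varrho.$$
Write $n=\dim V>r$ and $k=\dim W\le2Tr/m$. Let $E$ be a complement of $E_0$, of dimension $r_1$, so that $\varrho+r_1\le r$.

Restricting $V$ or enlarging $W$ does not increase $\varrho$, and enlarging $E_0$ by one dimension increases it by at most one. Minimality therefore has three consequences.

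1. $W$ is $m$-stable.
2. If $A\subset E$ is reducible at cost $(u,v)$, then $u+mv\ge T\dim A$.
3. For every rational $U\subset V^*$, the generic dimension of $R(\mathbf c)$ modulo $U$ is at least $\varrho-\dim U/T$.

By Lemma 6, $W$ is $m_0$-regular and $E$ is $K$-regular, where
$$m_0\asymp r^{3/5}(\log r)^{-1/2},\qquad K\asymp r^{1/5}(\log r)^{-3/2}.$$

**Lemma 16.** *Every non-zero $\alpha\in E\otimes\overline{\mathbb Q}$ has $h_W(\Gamma_\alpha)>r^{3/5}$.*

*Proof.* Otherwise let $A$ be the span of the conjugates of $\alpha$. All its members have $h_W=0$ on a single $\overline{\mathbb Q}$-subspace of codimension at most $u=r^{3/5}\dim A$.

Apply Lemma 4 three times, with $\delta=r^{-1/6}$. We obtain a rational subspace of codimension $O(u/\delta)$ on which every member of $A$ has
$$h_W\ll\delta^3u+u/(\delta m_0)\ll u/(\delta m_0).$$
Lemma 5 and property 2 now give $T\ll r^{3/5+1/6}\log^2r$. This is false, since $3/5+1/6<4/5$. ∎

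### 10.2. Regularity of the fibres

Assume for now that $k\ge1$. Let $\mathcal B\subset\mathbb P(W^*)\times\operatorname{Gr}(\varrho,V^*)$ be the closure of the graph of $\mathbf c\mapsto R(\mathbf c)$. A point $z\in\mathcal B$ consists of a line $\mathbf c(z)$ and a space $R_z\supset R(\mathbf c(z))$. Let $L_z\subset V$ be the kernel of $R_z$.

Let $X_z$ be the system on $L_z$ formed by $\ker\mathbf c(z)\subset W$ and $E$. It has $k-1$ quadratic and $r_1$ cubic forms. Its zeros are zeros of the original system.

**Lemma 17.** *Let $\mathcal B_1\subset\mathcal B$ be an irreducible subvariety whose image in $\mathbb P(W^*)$ has codimension $O(r/m_0)$. Then $X_z$ is $cK$-regular for all $z$ in a dense open subset of $\mathcal B_1$.*

*Proof.* Let $Z\subset W^*$ be an irreducible cone of codimension $s$. For a general rational subspace $S$ of dimension $s$, the set $Z+S$ is dense. The spaces $R(\mathbf c)$ with $\mathbf c\in S$ span at most $sr$ dimensions, and modulo this span, general points of $Z$ behave like general points of $W^*$. By property 3, general $\mathbf c_1,\dots,\mathbf c_4\in Z$ therefore satisfy
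$$\dim\sum R(\mathbf c_i)\ge4\varrho-4(s+3)r/T.$$
So for any points $z_i$ above them, the $L_{z_i}$ have overlap at most $4(s+3)r/T$.

We claim that $h_W(\Gamma_\alpha|_{L_z})\ge c\,h_W(\Gamma_\alpha)$ for general $z\in\mathcal B_1$ and all $\alpha$. Otherwise, by constructibility, there is a $\rho$ such that the inequality fails for general $z$ at some $\alpha$ with $h_W(\Gamma_\alpha)=\rho$. These $\alpha$ form a set of dimension at most $\rho/K$. So for one fixed $\alpha$ it fails above a general point of a cone $Z$ of codimension $s\ll r/m_0+\rho/K$.

By Lemma 16 we have $\rho\ge m_0$. The overlap above is then
$$\ll\frac{r^2}{m_0T}+\frac{\rho r}{KT}\ll\frac{\rho}{\sqrt{\log r}}.$$
On $\bigcap L_{z_i}$, the space $W$ has defect $4r/m_0=o(\rho)$. Lemma 2 gives $\rho\ll c\rho+o(\rho)$, which is impossible for small $c$.

The same argument applies to the forms $B_\mu$. Replacing $W$ by $\ker\mathbf c(z)$ can only increase $h_W$, so the lemma follows. ∎

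### 10.3. A real point

**Lemma 18.** *If $Y\subset\mathbb P(V_{\mathbb C})$ is irreducible, of odd degree and of codimension at most $r$, then the image under $Q$ of the cone over $Y$ has codimension $O(r/m_0)$ in $W^*$.*

*Proof.* Take $W_1$ from Lemma 1 with $R=Cr$, and put $k_1=\dim W_1$. It suffices to show that the image in $W_1^*$ is dense. Suppose not, and choose $\mathbf c\in W_1^*$ outside its closure.

Let $X_0$ be the variety defined by $W_1$. Intersect $Y$ with $k_1-1$ quadrics spanning $\ker\mathbf c$. The intersection cycle has degree $2^{k_1-1}\deg Y$. By the choice of $\mathbf c$ it is supported on $X_0$, and its codimension there is less than $r$.

By Lemma 10, for $C$ large, a general linear section of $X_0$ of dimension $2r$ is a smooth complete intersection. By the Lefschetz hyperplane theorem, every cycle of codimension less than $r$ on this section is cohomologous to an integer multiple of a linear section. Its degree is thus divisible by $2^{k_1}$. So $\deg Y$ is even, a contradiction. ∎

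On $\mathbb P(V)\times\mathcal B$, the equations $x\in X_z$ are given by a section of the vector bundle
$$\big(\mathcal K^*\otimes\mathcal O(2)\big)\oplus\big(\mathcal R^*\otimes\mathcal O(1)\big)\oplus\mathcal O(3)^{r_1},$$
where $\mathcal K$ and $\mathcal R$ have fibres $\ker\mathbf c(z)$ and $R_z$.

Let $\xi$ be the hyperplane class of $\mathbb P(V)$. Modulo $2$, the top Chern class of the first summand is $c_{k-1}(\mathcal K^*)$. This is a zero-cycle of degree one on $\mathcal B$, since $\mathcal B$ is birational to $\mathbb P(W^*)$. The top Chern class of the whole bundle therefore has odd degree against $\xi^{\,n-1-\varrho-r_1}$.

This class is represented by a cycle which is defined over $\mathbb R$ and supported on the zero locus of the section [9, §14.1]. So that locus contains a geometrically irreducible real variety $Y$ of dimension $n-1-\varrho-r_1$ and odd $\xi$-degree. Its real points are Zariski dense: a general real linear section of complementary dimension has odd degree and lies in any given dense open subset.

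The image of $Y$ in $\mathbb P(V)$ has odd degree and codimension at most $r$. By Lemma 18, Lemma 17 applies to the image $\mathcal B_1$ of $Y$ in $\mathcal B$. For general $z\in\mathcal B_1$, Lemma 10 shows that the projective variety $X_z$ has pure dimension
$$\dim Y-(k-1)=\dim Y-\dim\mathcal B$$
and is generically non-singular. It follows that $\mathcal B_1=\mathcal B$, and that the general fibre of $Y$ is a union of components of $X_z$.

We can therefore choose a real point $(x,z)\in Y$ with $z$ general and $x$ non-singular on $X_z$. By the implicit function theorem we may move $\mathbf c(z)$ to a nearby rational point, keeping both regularity and a non-singular real zero. Theorem 3, with $N=r^2$ and $\varepsilon=1/11$, gives a non-trivial rational zero of $X_z$.

If $k=0$, the system $E$ is $K$-regular. By Lemma 10 it defines a generically non-singular complete intersection of degree $3^{r_1}$, so it has a non-singular real zero. Theorem 3 applies again. This completes the proof of Theorem 1. ∎
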